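\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aq}{\boldsymbol{\alpha}_q}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Finite subgroups and $A_1$-type subgroups]{$A_1$-type subgroups containing completely reducible subgroups $\mathrm{(P)SL}_2(q)$}
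\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20G15; Secondary 20G41, 20E28, 14L24}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field $K$ of characteristic $p>0$ and let $q$ be a power of $p$. We show that every homomorphism $\SL_2(q)\to G$ with $G$-completely reducible image extends to a morphism $\SL_2(K)\to G$. No condition is placed on $p$, on $q$, on the type of $G$, or on the unipotent classes meeting the image. As a consequence, we obtain a uniform version of the theorem of Burness and Testerman on subgroups $\PSL_2(p)$ containing a regular unipotent element. We also prove that all subgroups $\PSL_2(q)$ of $E_7$ and $E_8$ are strongly imprimitive. This settles the defining characteristic $\PSL_2$ case of the maximal subgroup problem for the corresponding finite groups.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

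Fix an algebraically closed field $K$ of characteristic $p>0$, a power $q$ of $p$, and a connected reductive group $G$ over $K$. By an \emph{$A_1$-type subgroup} of $G$ we mean a closed connected simple subgroup of rank one. Given a subgroup $X$ of $G$ isomorphic to $\SL_2(q)$ or $\PSL_2(q)$, one would like to know whether $X$ lies in an $A_1$-type subgroup. For $G=\GL(V)$, Steinberg's restriction theorem \cite{St} shows that it does if $V$ is a semisimple $X$-module, and without semisimplicity it need not. The corresponding hypothesis for general $G$ is due to Serre. A subgroup is \emph{$G$-completely reducible} if it lies in a Levi factor of every parabolic subgroup containing it, and it is \emph{$G$-irreducible} if it lies in no proper parabolic subgroup.

Seitz and Testerman \cite{ST1} established the containment for $G$-irreducible subgroups of the classical groups, and of the exceptional groups when $p$ is large ($p>113$ for $E_8$). In \cite{ST2} they treated subgroups $\PSL_2(q)$ containing a semiregular unipotent element, assuming that $q>p$ or that $\PGL_2(p)$ normalizes $X$. Burness and Testerman \cite{BT} dealt with the subgroups $\PSL_2(p)$ of exceptional groups that contain a regular unipotent element. With the help of machine calculations, they showed that these lie in $A_1$-type subgroups, apart from certain subgroups of parabolic subgroups, found by Craven, for $(G,p)=(E_6,13)$ and $(E_7,19)$.

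For arbitrary unipotent classes in the exceptional groups, work has concentrated on placing $X$ in some proper subgroup of positive dimension. Liebeck and Seitz \cite{LS98} achieved this for large $q$, their condition for $E_8$ being $q>1312\cdot(2,p-1)$. Craven \cite{Cr1,Cr2} dealt with the small fields for $F_4$, $E_6$ and $E_7$, leaving open $q=7$ and $q=8$ for $E_7$. As far as we know, the small fields have remained open for $E_8$. Our main theorem answers the original question in full.

\begin{theorem}\label{t:main}
Let $G$ be a connected reductive group over an algebraically closed field $K$ of characteristic $p>0$, let $q$ be a power of $p$, and let $\rho:\SL_2(q)\to G$ be a homomorphism with $G$-completely reducible image. Then $\rho$ extends to a morphism of algebraic groups $\varphi:\SL_2(K)\to G$.

In particular, every $G$-completely reducible subgroup of $G$ isomorphic to $\SL_2(q)$ or $\PSL_2(q)$ is contained in an $A_1$-type subgroup.
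\end{theorem}

\begin{remark}
Some comments on this statement are in order.
\begin{itemize}
\item[(a)] Bad primes are allowed, and so are $q=2$ and $q=3$. The proof is the same for all types. It uses no computer calculations, and no classification of unipotent classes or of subgroups.
\item[(b)] If $G$ is semisimple and the image of $\rho$ is $G$-irreducible, then there is a canonical choice of $\varphi$ (Theorem \ref{t:can}). For this choice, the weights of the diagonal torus on $\Lie(G)$ are at most $2q$, and at most $2q-2$ if $p$ is good. The Steinberg module shows that the second bound is sharp.
\item[(c)] Complete reducibility cannot be omitted, as Theorem \ref{t:reg} below shows.
\item[(d)] We make no claim about finite groups of Lie type of higher rank.
\end{itemize}
\end{remark}

For $q=p$ we also obtain a uniqueness theorem, valid for every unipotent class. Put $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Following Seitz \cite{Se}, call an $A_1$-type subgroup \emph{good} if its weights on $\Lie(G)$ are at most $2p-2$.

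\begin{theorem}\label{t:uni}
Suppose $p$ is good for $G$, and let $\rho,\rho':\SL_2(p)\to G$ have $G$-completely reducible images.
\begin{itemize}
\item[{\rm (i)}] If $G$ is simple and the image of $\rho$ is $G$-irreducible, then this image lies in a good $A_1$-type subgroup and $\rho(u)$ is distinguished.
\item[{\rm (ii)}] The maps $\rho$ and $\rho'$ are $G$-conjugate if and only if $\rho(u)$ and $\rho'(u)$ are $G$-conjugate.
\end{itemize}
\end{theorem}

Results in the opposite direction, which deduce irreducibility from the presence of a distinguished element, can be found in \cite{BBMR}. For regular elements we can describe all homomorphisms, completely reducible or not.

\begin{theorem}\label{t:reg}
Let $G$ be simple and adjoint with Coxeter number $h$, and suppose $p\geqs 5$. Homomorphisms $\rho:\SL_2(p)\to G$ with $\rho(u)$ regular exist only if $p\geqs h$, and their $G$-conjugacy classes are then as follows:
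\begin{itemize}
\item[{\rm (i)}] the class of the restriction of a principal homomorphism $\SL_2(K)\to G$;
\item[{\rm (ii)}] if $p=h+1$, one class for each simple root $\alpha$ with coefficient $1$ in the highest root, the image lying in the maximal parabolic subgroup attached to $\alpha$;
\item[{\rm (iii)}] if $G=\PGL_p(K)$, the class afforded by the projective cover of the trivial module.
\end{itemize}
In {\rm (ii)} and {\rm (iii)} the image is not contained in an $A_1$-type subgroup.
\end{theorem}

For exceptional $G$ this recovers \cite[Theorem 1]{BT}, and it explains the exceptions there: when $p=h+1$, the number of classes is the order of the fundamental group of the root system. (For $E_6$ there are two classes in (ii), one for each class of $D_5$-parabolic subgroups. A graph automorphism interchanges them.)

Our last result concerns maximal subgroups of finite groups. Let $G$ be adjoint of type $E_7$ or $E_8$, and let $\mathcal{A}$ be the group of abstract automorphisms of $G$ generated by the inner automorphisms and the standard Frobenius map. A finite subgroup $X$ is \emph{strongly imprimitive} if it lies in a proper closed subgroup of positive dimension that is invariant under the stabilizer of $X$ in $\mathcal{A}$.

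\begin{theorem}\label{t:max}
If $G$ is adjoint of type $E_7$ or $E_8$ and $q\geqs 4$ is a power of $p$, then every subgroup $\PSL_2(q)$ of $G$ is strongly imprimitive.
\end{theorem}

As explained in \cite[Chapter 3]{Cr1}, it follows that in an almost simple group with socle $E_7(p^b)$ or $E_8(p^b)$, every maximal subgroup with socle $\PSL_2(p^a)$ arises from a subgroup of $G$ of positive dimension. For $E_7$ the cases $q=7,8$ are the new ones.

Here is an outline of the proof of Theorem \ref{t:main}. We may assume that the image of $\rho$ is irreducible, and we look for a proper connected subgroup of $G\times \SL_2(K)$ containing the graph of $\rho$. In Section \ref{s:prel} we attach an optimal cocharacter $\lambda$ to the image of a Sylow $p$-subgroup and we bound its weights. Vectors fixed by an irreducible subgroup have closed orbits, so it is enough to find a polynomial covariant of $\SL_2(q)$ whose weights, for a cocharacter built from $\lambda$, are non-negative. In Section \ref{s:cov} we produce covariants by trivializing a $G$-torsor on the plane of Dickson invariants. In Section \ref{s:red} we differentiate the trivialization along $v\mapsto v+\tau v^{(q)}$ and show that a covariant of the required kind exists. Theorem \ref{t:main} then follows in Section \ref{s:main}, and the remaining theorems are proved in Section \ref{s:app}.

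Several of the tools are borrowed. Optimal cocharacters are due to Kempf \cite{Ke} and Rousseau, and our use of them is modelled on Premet's treatment of nilpotent orbits \cite{Pr}. Lemma \ref{l:opt}(iii) is a form of a theorem of Kirwan, Ness and Ramanan--Ramanathan \cite{RR}. The last step of Proposition \ref{p:phi} is Grothendieck's splitting theorem for a weighted projective line (compare \cite{MT}).

\section*{Notation}

We write $S=\SL_2(K)$, $S(q)=\SL_2(q)$, $\iota:S(q)\to S$ for the inclusion, and $\g=\Lie(G)$. Put
\[
u(c)=\begin{pmatrix}1&c\\0&1\end{pmatrix},\quad U=\{u(c)\mid c\in\F_q\},\quad s=\mathrm{diag}(\xi,\xi^{-1}),\quad B=U\langle s\rangle,
\]
where $\xi$ generates $\F_q^\times$. The conjugates of $U$ generate $S(q)$. We write $\aq=\Spec K[\tau]/(\tau^q)$ for the Frobenius kernel of order $q$ in the additive group. The variables $\tau,\tau'$ always satisfy $\tau^q=\tau'^q=0$.

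\emph{Cocharacters are allowed to be rational.} Thus a cocharacter has the form $\lambda=\eta/d$, with $\eta:\mathbb{G}_m\to G$ a homomorphism and $d$ a positive integer, and $t^\lambda$ means $\eta(t^{1/d})$. A subgroup \emph{contains} $\lambda$ if it contains the image of $\eta$. The parabolic subgroup of $\lambda$ is $P_\lambda$, with unipotent radical $R_\lambda$. For a rational $G$-module $V$, we denote by $V(\lambda,\geqs j)$ the sum of the weight spaces of weight at least $j$. This filtration does not change if $\lambda$ is replaced by an $R_\lambda$-conjugate. We fix a conjugation-invariant length $|\lambda|$, defined by a rational inner product invariant under the Weyl group. Finally, $\lambda_0$ is the cocharacter of $S$ with $t^{\lambda_0}=\mathrm{diag}(t^{1/2},t^{-1/2})$.

\section{Preliminaries}\label{s:prel}

Throughout this section, $G$ is semisimple and $\rho:S(q)\to G$ is a non-trivial homomorphism with $G$-irreducible image $X$.

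\subsection{Instability}

We need the following results of Kempf \cite[Theorem 3.4, Corollary 3.5]{Ke}.

\begin{thm}\label{t:kempf}
Let $w$ be a non-zero vector in a $G$-module $V$.
\begin{itemize}
\item[{\rm (i)}] If the orbit of $w$ is not closed, then the stabilizer of $w$ lies in a proper parabolic subgroup.
\item[{\rm (ii)}] Let $m>0$ and suppose $w\in V(\lambda,\geqs m)$ for some $\lambda$. Then there are such cocharacters of minimal length. They all have the same parabolic subgroup $P$, they form one orbit under its unipotent radical, and each maximal torus of $P$ contains one of them.
\end{itemize}
\end{thm}

In (ii), an element of $G$ that preserves the set of shortest cocharacters normalizes $P$, and so lies in $P$.

\begin{lem}\label{l:closed}
Suppose $\rho(U)\leqs R_\lambda$, and let $f\in V(\lambda,\geqs 0)$ be fixed by $X$. Then the identity component of the stabilizer of $f$ contains $X$ and an $R_\lambda$-conjugate of $\lambda$. In particular, if $V$ is an $S$-module, then every $S(q)$-fixed vector in $V(\lambda_0,\geqs 0)$ is fixed by $S$.
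\end{lem}

\begin{proof}
Let $H$ be the stabilizer. The orbit of $f$ is closed by Theorem \ref{t:kempf}(i), so it contains $f_0=\lim_{t\to0}t^\lambda f$. By \cite[Theorem 3.3]{BMRT}, a limit along $\lambda$ that lies in the same $G$-orbit lies in the same $R_\lambda$-orbit. As $\lambda$ fixes $f_0$, some $R_\lambda$-conjugate $\lambda'$ of $\lambda$ lies in $H$. Conjugation by $\lambda'$ contracts $\rho(U)$ to the identity inside $H$, so $\rho(U)\leqs H^0$. Since $X$ normalizes $H^0$, we get $X\leqs H^0$. The last statement holds because the proper connected subgroups of $S$ are reducible.
\end{proof}

\subsection{Optimal cocharacters}

Fix a closed embedding $G\leqs \SL(V_0)$. There are unique $\rho_k\in\End(V_0)$, with $\rho_0=1$, such that
\[
\rho(u(c))=\sum_{k=0}^{q-1}c^k\rho_k\qquad(c\in\F_q).
\]
Call a cocharacter $\lambda$ of $G$ \emph{admissible} for $\rho$ if $\rho_k\in\End(V_0)(\lambda,\geqs k)$ for all $k$, and \emph{optimal} if it is admissible of minimal length. If $\lambda$ is admissible, then $\rho(U)\leqs R_\lambda$. For example, $\lambda_0$ is optimal for $\iota$.

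Say that $F\in K[G]$ has degree $j$ if $F(t^\lambda gt^{-\lambda})=t^jF(g)$. The matrix entries generate $K[G]$, so $\lambda$ is admissible if and only if
\begin{equation}\label{e:intr}
\text{for all $j$ and all $F$ of degree $j$, the map $c\mapsto F(\rho(u(c)))$ has degree at most $j$.}
\end{equation}
Here functions on $\F_q$ are identified with polynomials of degree less than $q$, and the zero function has degree $-\infty$. So admissibility is independent of $V_0$. In particular, it is unaffected by passing to a closed semisimple subgroup containing $X$ and $\lambda$.

\begin{lem}\label{l:factor}
A cocharacter of $G$ is admissible, respectively optimal, if and only if the same is true of its image in each simple factor of the adjoint group. In particular, optimality does not depend on the choice of length.
\end{lem}

\begin{proof}
Either admissibility condition implies that $\rho(U)\leqs R_\lambda$, and then \eqref{e:intr} can be tested on $K[R_\lambda]$. The group $R_\lambda$ maps isomorphically, and $\lambda$-equivariantly, onto the product of the corresponding subgroups of the adjoint factors. This proves the claim on admissibility. The rest follows because an invariant inner product is an orthogonal sum over the simple factors, and is unique up to a scalar on each.
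\end{proof}

For admissible $\lambda$, let $\psi_k$ be the component of $\rho_k$ of weight $k$, and put $\psi(\tau)=\sum_{k<q}\tau^k\psi_k$.

\begin{lem}\label{l:opt}
The following hold.
\begin{itemize}
\item[{\rm (i)}] There is an optimal cocharacter $\lambda$ commuting with $\rho(s)$. The optimal cocharacters are precisely its $R_\lambda$-conjugates.
\item[{\rm (ii)}] The map $\psi$ is a homomorphism of group schemes $\aq\to G$.
\item[{\rm (iii)}] Let $\lambda$ be optimal. If $\lambda'$ is a cocharacter of $G$ with $\psi_k\in\End(V_0)(\lambda',\geqs k)$ for all $k$, then $|\lambda'|\geqs|\lambda|$. Moreover, every element of $G(K)$ commuting with $\psi$ lies in $P_\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
The $p$-group $\rho(U)$ lies in $R_\eta$ for some $\eta$. Each $\rho_k$ with $k\geqs1$ is a linear combination of the elements $\rho(u(c))-1$, so a large multiple of $\eta$ is admissible. Put $m=(q-1)!$ and $w=(\rho_k^{\otimes m/k})_{1\leqs k<q}$. A cocharacter is admissible exactly when all its weights occurring in $w$ are at least $m$, so Theorem \ref{t:kempf}(ii) applies. Conjugation by $\rho(s)$ multiplies each $\rho_k$ by a scalar. Hence the semisimple element $\rho(s)$ lies in $P$, and therefore in a maximal torus of $P$. This gives (i).

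By \eqref{e:intr}, the map from $K[G]$ to the algebra of functions on $\F_q$ respects the filtrations by degree. The associated graded map $K[G]\to K[\tau]/(\tau^q)$ is the point $\psi(\tau)$, which therefore lies in $G$. Comparing coefficients in $\rho(u(c))\rho(u(c'))=\rho(u(c+c'))$ gives $\rho_i\rho_j=\binom{i+j}{i}\rho_{i+j}$, where $\rho_k=0$ for $k\geqs q$. The $\psi_k$ inherit these relations, and (ii) follows.

In (iii), some $\psi_k$ with $k\geqs1$ is non-zero, for otherwise $\lambda$ could be scaled down. So Theorem \ref{t:kempf}(ii) applies to the $\psi_k$ as it did to the $\rho_k$. Let $P'$ be the resulting parabolic subgroup. The image of $\lambda$ rescales each $\psi_k$, so it lies in a maximal torus $T$ of $P'$. Let $\lambda'$ be a shortest cocharacter for the $\psi_k$ lying in $T$, so that $|\lambda'|\leqs|\lambda|$. Each $T$-weight component of $\rho_k$ is either a component of $\psi_k$, or has $\lambda$-weight greater than $k$. Hence $(1-\epsilon)\lambda+\epsilon\lambda'$ is admissible for small rational $\epsilon>0$, and strict convexity of the squared length forces $\lambda'=\lambda$. Thus $P'=P_\lambda$ and both assertions follow.
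\end{proof}

\subsection{Bounds on weights}

Assume now that $G$ is simple and that $\lambda$ is optimal. Write $\Ad\psi(\tau)=\sum_{l<q}\tau^l\Psi_l$. The operator $\Psi_l$ raises $\lambda$-weights by $l$, and
\begin{equation}\label{e:div}
\Psi_i\Psi_j=\tbinom{i+j}{i}\Psi_{i+j},\qquad\text{where $\Psi_l=0$ for $l\geqs q$.}
\end{equation}

\begin{prop}\label{p:height}
The weights of $\lambda$ on $\g$ are at most $q$.
\end{prop}

\begin{proof}
Let $N$ be the largest weight and suppose $N>q$. Choose a maximal torus containing $\lambda$, a positive system for which $\lambda$ is dominant, a root $\beta_0$ of weight $-N$, and a root vector $b\ne0$ for $\beta_0$.

Let $\mathcal{N}$ be the kernel of $G(K[t]/(t^{2q+1}))\to G(K)$. This is a smooth algebraic group, with Lie algebra $\g\otimes J$, where $J=tK[t]/(t^{2q+1})$. Each $g\in\mathcal{N}$ lies in the big cell, and we write $g_\beta\in J$ for its coordinate at the root $\beta$. Let $\aq$ act on $\mathcal{N}$ by
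\[
(\tau\cdot g)(t)=\psi(\tau)^{-1}\,g\bigl(t/(1+\tau t)\bigr)\,\psi(\tau).
\]
The substitution sends $t$ to $\sum_{i<q}(-\tau)^it^{i+1}$ and fixes $t^q$. So $J$, which has dimension $2q$, is generated by $t$ and $t^{q+1}$, and is therefore free over the group algebra of $\aq$. It follows that $\g\otimes J$ is injective, whence $H^1(\aq,\g\otimes J)=0$. The obstructions to lifting fixed points through small extensions of Artin algebras lie in this cohomology group. Thus the fixed point subgroup scheme $\mathcal{N}^{\aq}$ is smooth.

By \eqref{e:div}, the element $t^q\sum_{l<q}t^{-l}\Psi_lb$ of $\g\otimes J$ is fixed by $\aq$, since $t^{-1}$ is sent to $t^{-1}+\tau$. Its $\beta_0$-component is $t^qb$. By smoothness, there is a $K$-point $g$ of $\mathcal{N}^{\aq}$ for which the coefficient of $t^q$ in $g_{\beta_0}$ is non-zero. Lift $g$ to $G(K[[t]])$ by lifting its coordinates. Then
\begin{equation}\label{e:fix}
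g\bigl(t/(1+\tau t)\bigr)=\psi(\tau)\,g(t)\,\psi(\tau)^{-1}\,e(\tau,t),\qquad e\equiv 1 \bmod t^{2q+1}.
\end{equation}

Let $\epsilon$ be the minimum of $\operatorname{ord}_t(g_\beta)/|\langle\beta,\lambda\rangle|$ over the roots $\beta$ of negative weight. Then $0<\epsilon\leqs q/N<1$. The element $t^{\epsilon\lambda}g(t)t^{-\epsilon\lambda}$ is regular at $t=0$, and its value $g_0$ there is a non-trivial element of $R_{-\lambda}$.

In \eqref{e:fix}, replace $\tau$ by $t^{-\epsilon}\tau$, conjugate by $t^{\epsilon\lambda}$, and let $t\to 0$. The argument of $g$ on the left becomes $t/(1+\tau t^{1-\epsilon})$. As $\epsilon<1$, the left side tends to $g_0$. On the right, $t^{\epsilon\lambda}\psi(t^{-\epsilon}\tau)t^{-\epsilon\lambda}=\psi(\tau)$. The big cell coordinates of the last factor differ from those of the identity by terms of order at least $2q+1-\epsilon(q-1)-\epsilon N>0$, so that factor tends to $1$. Hence $g_0$ commutes with $\psi$. As $P_\lambda\cap R_{-\lambda}=1$, this contradicts Lemma \ref{l:opt}(iii).
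\end{proof}

The next refinement is not used in the proof of Theorem \ref{t:main}.

\begin{lem}\label{l:good}
If $p$ is very good for $G$, then every vector in $\g$ fixed by $\psi$ lies in $\g(\lambda,\geqs0)$. If $p$ is good, then the weights of $\lambda$ on $\g$ are at most $q-1$.
\end{lem}

\begin{proof}
In very good characteristic, and also in $\GL_n$, centralizers of subgroup schemes are smooth \cite[Theorem 1.1]{He}. So the centralizer of $\psi$ is a subgroup scheme of $P_\lambda$, by Lemma \ref{l:opt}(iii), and the first claim follows on taking Lie algebras. Let $b\neq 0$ have lowest weight $-N$, and choose $l<q$ maximal with $\Psi_lb\ne0$. By \eqref{e:div}, $\psi$ fixes $\Psi_lb$, so $l-N\geqs0$. In type $A$, we lift $\psi$, which takes its values in $R_\lambda$, to $\GL_n$ and argue there.
\end{proof}

\section{A matrix of covariants}\label{s:cov}

Keep $G$ and $\rho$ as in Section \ref{s:prel}. Fix an optimal cocharacter $\lambda$ commuting with $\rho(s)$, and an integer $d>0$ such that $d\lambda$ is integral.

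Let $S(q)$ act on column vectors $v$ with entries $x,y$, and put
\[
n=x^q-xy^{q-1},\qquad \Delta=yn=x^qy-xy^q,\qquad Q=\frac{x^{q^2}y-xy^{q^2}}{\Delta}=n^{q-1}+y^{q(q-1)}.
\]
Then $K[x,y]^U=K[y,n]$, and $K[x,y]^{S(q)}=K[\Delta,Q]$ by Dickson's theorem \cite{Di}. Define
\[
Y=\Spec K[x,y,\ell]/(\ell^d-\Delta),\qquad \A=Y/S(q)=\Spec K[\ell,Q],
\]
where $S(q)$ fixes $\ell$. We continue to write $v$ for a point of $Y$. Let $Y^\circ\subset Y'$ be the open subsets $\ell\ne0$ and $n\ne0$ of $Y$, and let $\A^\circ$ be the open subset $\ell\neq0$ of $\A$. The complement of $Y^\circ$ in $Y'$ is the curve $y=\ell=0$, $x\ne0$. The surface $Y'$ is smooth along this curve, on which $\ell$ and $y$ vanish to orders $1$ and $d$. We interpret $\Delta^{1/d}$ as $\ell$, so that $\Delta^\lambda$ is a morphism $Y^\circ\to G$.

The diagonalizable group scheme
\[
D=\{(a,b)\in\mathbb{G}_m^2\mid b^d=a^{q+1}\}
\]
acts on $Y$ by $(x,y,\ell)\mapsto(ax,ay,b\ell)$, commuting with $S(q)$. We call a function \emph{homogeneous} if it is an eigenvector for $D$. Such a function has a rational degree, where $x,y,\ell,Q$ have degrees $1$, $1$, $(q+1)/d$ and $q(q-1)$.

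\begin{prop}\label{p:phi}
There exist a morphism $\Phi:Y^\circ\to G$ and a homomorphism $\mu:D\to G$ such that:
\begin{itemize}
\item[{\rm (i)}] $\Phi(gv)=\rho(g)\Phi(v)$ for $g\in S(q)$;
\item[{\rm (ii)}] $\Phi(zv)=\Phi(v)\mu(z)^{-1}$ for all scheme-valued points $z$ of $D$;
\item[{\rm (iii)}] $\Theta=\Delta^\lambda\Phi$ extends to a morphism $Y'\to G$, and $\Theta(1+\tau,0,0)=\psi(\tau)\Theta(1,0,0)$.
\end{itemize}
\end{prop}

\begin{proof}
We construct a $D$-equivariant right $G$-torsor on $\A$, and then trivialize it.

\smallskip
\noindent\emph{Step 1: The open part.} The group $S(q)$ acts freely on $Y^\circ$. Letting it act on $Y^\circ\times G$ by $g(v,h)=(gv,\rho(g)h)$, we obtain a $G$-torsor $\mathcal{P}^\circ=(Y^\circ\times G)/S(q)$ over $\A^\circ$. The group $D$ acts on it through the first factor.

\smallskip
\noindent\emph{Step 2: A neighbourhood of $\ell=0$.} Let $W'=\Spec K[\ell,n^{\pm1}]$, and regard $y=\ell^d/n$ as a function on $W'$. Then
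\[
K[Y']=K[W'][x]/(x^q-y^{q-1}x-n).
\]
So $Y'\to W'$ is a torsor under the finite flat $W'$-group scheme $\mathcal{U}=\{c\mid c^q=y^{q-1}c\}$, acting by $x\mapsto x+c$. Where $\ell\neq 0$, the map $c\mapsto u(c/y)$ identifies $\mathcal{U}$ with $U$. Put
\[
\chi(c)=\Delta^\lambda\rho(u(c/y))\Delta^{-\lambda}=\sum_{k<q}(cn)^k\,\Delta^{-k}\bigl(\Delta^\lambda\rho_k\Delta^{-\lambda}\bigr).
\]
Since $\lambda$ is admissible, this expression is regular on all of $\mathcal{U}$, and it equals $\psi(nc)$ where $\ell=0$. It defines a homomorphism $\mathcal{U}\to G\times W'$, because it does so where $\ell\ne0$ and $\mathcal{U}$ is flat.

Let $\mathcal{P}'=(Y'\times G)/\mathcal{U}$ be the $G$-torsor over $W'$ induced by $\chi$. Where $\ell\ne0$, the map $(v,h)\mapsto(v,\Delta^\lambda h)$ identifies $(Y^\circ\times G)/U$ with $\mathcal{P}'$. Since $\rho(s)$ commutes with $\lambda$, the actions of $s$ and of $z=(a,b)\in D$ become
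\[
(v,h)\mapsto(sv,\rho(s)h),\qquad (v,h)\mapsto(zv,(d\lambda)(b)h).
\]
These formulae are regular on $Y'\times G$, so both actions extend to $\mathcal{P}'$. Now $\langle s\rangle$ acts freely on $W'$, with quotient $W=\Spec K[\ell,m^{\pm1}]$, where $m=n^{q-1}$. We obtain a $D$-equivariant torsor on $W$ which agrees over $Y^\circ/B$ with the pullback of $\mathcal{P}^\circ$.

\smallskip
\noindent\emph{Step 3: Gluing.} The map $W\to\A$ is given by $Q=m+\ell^{dq(q-1)}m^{-q}$. It is \'etale, and it maps the subscheme $\ell=0$ isomorphically onto $\{\ell=0,\,Q\ne0\}$. Thus $\A^\circ$ and $W$ form an \'etale cover of $\A\setminus\{0\}$, and $W\times_\A W$ is the union of two open sets, namely the diagonal and the part above $\A^\circ$. The identification in Step 2 therefore gives a descent datum, and we obtain a $D$-equivariant $G$-torsor on $\A\setminus\{0\}$.

A torsor under a reductive group on the complement of a closed point in a regular surface extends to the whole surface \cite[Th\'eor\`eme 6.13]{CTS}. Let $\mathcal{P}\to\A$ be the extension. The action of $D$ also extends, since $\mathcal{P}$ is affine over $\A$ and regular functions on $D\times(\A\setminus\{0\})$ extend to $D\times\A$.

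\smallskip
\noindent\emph{Step 4: Trivializing.} Choose a $K$-point $o$ of $\mathcal{P}$ above the origin. There is a homomorphism $\mu:D\to G$ with $zo=o\mu(z)$, and $o$ is fixed by the twisted action $w\mapsto zw\mu(z)^{-1}$. Grade $K[\mathcal{P}]$ by this action. As $\mathcal{P}\to\A$ is smooth, we can complete $\ell,Q$ to a system of homogeneous local parameters at $o$. Setting the additional parameters equal to zero gives a $K[\ell,Q]$-algebra homomorphism $K[\mathcal{P}]\to K[[\ell,Q]]$, which respects the gradings modulo every power of $(\ell,Q)$. Since $\ell$ and $Q$ have positive degrees, a homogeneous power series is a polynomial. So we have found a section of $\mathcal{P}$ over $\A$ that is equivariant for the twisted action.

Over $\A^\circ$, this section is given by a morphism $\Phi$ satisfying (i) and (ii). Over $W'$, it is given by a morphism $\Theta:Y'\to G$ which extends $\Delta^\lambda\Phi$ and satisfies $\Theta(x+c,y,\ell)=\chi(c)\Theta(x,y,\ell)$. Evaluating at $(1,0,0)$, where $n=1$ and $\mathcal{U}=\aq$, gives (iii).
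\end{proof}

\section{A reduction theorem}\label{s:red}

We write $\tilde\rho=(\rho,\iota):S(q)\to G\times S$. The image of $\tilde\rho$ is irreducible in $G\times S$, since both of its projections are irreducible. By Lemma \ref{l:factor}, the cocharacter $\gamma=(\lambda,\lambda_0)$ is optimal for $\tilde\rho$.

\begin{thm}\label{t:red}
Let $G$ be simple and adjoint, and let $\rho:S(q)\to G$ have $G$-irreducible image. Then some proper closed connected subgroup of $G\times S$ contains the image of $\tilde\rho$ and an optimal cocharacter for $\tilde\rho$.
\end{thm}

\begin{proof}
Suppose not. Take $\Phi$, $\Theta$ and $\mu$ from Proposition \ref{p:phi}. Let $\nu$ be $1/d$ times the cocharacter $t\mapsto\mu(t^d,t^{q+1})$.

\smallskip
\noindent\emph{Step 1: An inequality for covariants.} Let $V$ be a $G$-module with $V^G=0$. Let $\sigma:Y^\circ\to V$ be a non-zero $S(q)$-equivariant morphism, homogeneous of degree $-j$, such that $\Delta^\lambda\sigma$ is regular on $Y'$. By homogeneity we can write $\sigma=\Delta^{-r}f$, where $r\in\frac1d\mathbb{Z}$ and $f\in V\otimes K[x,y]$ is not divisible by $\Delta$. The degree of $f$ is
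\begin{equation}\label{e:deg}
e=(q+1)r-j.
\end{equation}
As $S(q)$ is transitive on the lines making up $\Delta=0$, the polynomial $f$ is not divisible by $y$. Writing $N(V)$ for the largest $\lambda$-weight on $V$, we claim that
\begin{equation}\label{e:ineq}
r\leqs N(V)\qquad\text{and}\qquad j<(q-1)r.
\end{equation}

Let $f_w$ be the component of $f$ in the weight space of $V$ of $\lambda$-weight $w$. Since $\Delta^{w-r}f_w$ is regular on $Y'$, every monomial $x^{e-i}y^i$ occurring in $f_w$ has $i\geqs r-w$. For some $w$ the value $i=0$ occurs, and this gives the first inequality.

Let $G\times S$ act on $V\otimes K[x,y]$ by $((g,h)f)(v)=gf(h^{-1}v)$. Then $f$ is fixed by the image of $\tilde\rho$. The monomial $x^{e-i}y^i$ has $\lambda_0$-weight $i-e/2$, so every $\gamma$-weight occurring in $f$ is at least
\[
r-e/2=\bigl(j-(q-1)r\bigr)/2.
\]
If this number were non-negative, then by Lemma \ref{l:closed} the identity component of the stabilizer of $f$ would contain the image of $\tilde\rho$ and an optimal cocharacter. This subgroup is proper because $V^G=0$, contrary to our supposition. So \eqref{e:ineq} holds.

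\smallskip
\noindent\emph{Step 2: Bounding $\nu$.} Let $\nu^+$ and $\lambda^+$ be the dominant conjugates of $\nu$ and $\lambda$ in a fixed maximal torus. Let $V$ be the simple module of highest weight $\omega\ne0$, and choose a $\mu(D)$-eigenvector $w\in V$ of $\nu$-weight $j=\langle\omega,\nu^+\rangle$. Step 1 applies to $\sigma=\Phi w$ and gives
\[
\langle\omega,\nu^+\rangle<(q-1)\langle\omega,\lambda^+\rangle.
\]
If $\nu\neq0$, take $\omega$ proportional to the inner product with $\nu^+$ and use the Cauchy--Schwarz inequality. Whether or not $\nu$ is zero, we get
\begin{equation}\label{e:short}
|\nu|<(q-1)|\lambda|.
\end{equation}
Taking $\omega$ to be the highest root and using Proposition \ref{p:height}, we also see that
\begin{equation}\label{e:alcove}
\text{the weights of $\nu$ on $\g$ are less than $q(q-1)$.}
\end{equation}

\smallskip
\noindent\emph{Step 3: A cocycle.} The group scheme $\aq$ acts on $Y$, commuting with $S(q)$, by
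\[
\theta_\tau:(x,y,\ell)\mapsto(x+\tau x^q,\,y+\tau y^q,\,\ell).
\]
Indeed, direct substitution gives $\Delta\circ\theta_\tau=\Delta$ and $Q\circ\theta_\tau=Q+\tau\Delta^{q-1}$. Define
\[
C(\tau)=\sum_{k<q}\tau^kC_k=\Phi^{-1}\cdot(\Phi\circ\theta_\tau)=\Theta^{-1}\cdot(\Theta\circ\theta_\tau),
\]
viewed as a matrix on $V_0$. The entries of $C_k$ are $S(q)$-invariant functions on $Y^\circ$ that are regular on $Y'$, so they lie in $K[\ell,Q]$. We write $C(\tau;\ell,Q)$ accordingly. By construction,
\begin{equation}\label{e:coc}
C(\tau+\tau';\ell,Q)=C(\tau;\ell,Q)\,C(\tau';\ell,Q+\tau\Delta^{q-1}).
\end{equation}
For $z=(a,b)\in D$ we have $\theta_\tau(zv)=z\,\theta_{a^{q-1}\tau}(v)$, so Proposition \ref{p:phi}(ii) yields
\begin{equation}\label{e:hom}
C_k(zv)=a^{k(q-1)}\mu(z)C_k(v)\mu(z)^{-1}.
\end{equation}
Hence the coefficient of $\ell^iQ^m$ in $C_k$ has $\nu$-weight
\begin{equation}\label{e:wt}
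i(q+1)/d+(q-1)(mq-k).
\end{equation}

Suppose $C$ is independent of $Q$, and put $\Theta_0=\Theta(1,0,0)$. By Proposition \ref{p:phi}(iii),
\[
\Theta_0^{-1}\psi(\tau)\Theta_0=C(\tau;0,1)=C(\tau;0,0).
\]
By \eqref{e:wt}, each $\psi_k$ then has weight $k$ for the $\Theta_0$-conjugate of $-\nu/(q-1)$. Lemma \ref{l:opt}(iii) now contradicts \eqref{e:short}.

So there is a least $k$, with $0<k<q$, such that $C_k$ depends on $Q$. Since
\[
C(\tau;\ell,Q)\,C(\tau;\ell,0)^{-1}\equiv1+\tau^k\bigl(C_k(\ell,Q)-C_k(\ell,0)\bigr)\bmod \tau^{k+1},
\]
the difference $C_k(\ell,Q)-C_k(\ell,0)$ has its coefficients in $\g$. For $m\geqs2$ the weight \eqref{e:wt} exceeds $q(q-1)$. Thus \eqref{e:alcove} shows that $C_k$ has degree one in $Q$, and in particular $\partial C_k/\partial Q\ne0$.

\smallskip
\noindent\emph{Step 4: The contradiction.} Define morphisms $\sigma_l:Y^\circ\to\g$ by
\[
\sigma(\tau)=\sum_{l<q}\tau^l\sigma_l=\Ad(\Phi)\Bigl(\frac{\partial C(\tau)}{\partial Q}\,C(\tau)^{-1}\Bigr),
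\]
and put $\sigma_l=0$ for $l\geqs q$. Then $\sigma_l=0$ for $l<k$, while $\sigma_k=\Ad(\Phi)(\partial C_k/\partial Q)\ne0$. The map $\sigma_k$ is $S(q)$-equivariant and $\Ad(\Delta^\lambda)\sigma_k$ is regular on $Y'$. By \eqref{e:hom},
\[
\sigma_k(zv)=a^{-j}\sigma_k(v),\qquad\text{where } j=(q-1)(q-k).
\]
Also $\g^G=0$, because $G$ is adjoint. So Step 1 applies, and we write $\sigma_k=\Delta^{-r}f$. Here $r$ is an integer, since $\sigma_k$ is invariant under the subgroup scheme $a=1$ of $D$. From \eqref{e:ineq} and Proposition \ref{p:height} we get
\begin{equation}\label{e:range}
q-k<r\leqs q.
\end{equation}

For a function $F$ on $Y^\circ$, define $\partial_iF$ by $F\circ\theta_\tau=\sum_{i<q}\tau^i\partial_iF$. Differentiating \eqref{e:coc} with respect to $Q$, and using $\Phi\circ\theta_\tau=\Phi\, C(\tau)$, we find that $\sigma(\tau+\tau')=\sigma(\tau)+\sigma(\tau')\circ\theta_\tau$. Thus
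\[
\partial_i\sigma_l=\tbinom{i+l}{i}\sigma_{i+l}=\partial_l\sigma_i\qquad(0<i,l<q).
\]
There are three consequences. First, $\binom ki\sigma_k=\partial_i\sigma_{k-i}=0$ for $0<i<k$, so $k$ is a power of $p$ (possibly $1$). Second, $\partial_i\sigma_k=\partial_k\sigma_i=0$ for $0<i<k$. Third, $\partial_i\sigma_k=0$ for $q-k\leqs i<q$.

Since $\Delta$ is invariant under $\theta_\tau$, we have $\partial_if=0$ for the same values of $i$. Now $f(x,0)=x^ec$ with $0\ne c\in\g$, and $\theta_\tau$ sends $x^e$ to $x^e(1+\tau x^{q-1})^e$. It follows that
\[
\tbinom ei\equiv0\bmod p\qquad\text{for $0<i<k$ and for $q-k\leqs i<q$.}
\]
Let $e_0$ be the least non-negative residue of $e$ modulo $q$. By Lucas' theorem, the first range shows that $k$ divides $e_0$. The second shows that $e_0<q-k$, because $\binom{e}{e_0}\equiv1$. Hence $k\leqs e_0+k\leqs q-k$. But \eqref{e:deg} gives $r\equiv e_0+k \bmod q$, which is incompatible with \eqref{e:range}.
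\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Let $\rho$ be as in Theorem \ref{t:main}, and let $L$ be minimal among the Levi subgroups of $G$ containing its image. The image is $L$-irreducible \cite[Corollary 3.5]{BMR}. It is generated by unipotent elements, so it is an irreducible subgroup of the semisimple group $[L,L]$. There is nothing to prove if $\rho$ is trivial, so Theorem \ref{t:main} follows from the next result.

\begin{thm}\label{t:can}
Let $G$ be semisimple and let $\rho:S(q)\to G$ be non-trivial with $G$-irreducible image. Then there is a unique morphism $\varphi:S\to G$ extending $\rho$ such that $\varphi\circ\lambda_0$ is optimal for $\rho$.
\end{thm}

\begin{proof}
Let $\tilde X$ be the image of $\tilde\rho$. Choose a closed connected subgroup $\Gamma$ of $G\times S$, of least dimension, that contains $\tilde X$ and some optimal cocharacter $\gamma$ for $\tilde\rho$. Being connected and irreducible in $G\times S$, the group $\Gamma$ is semisimple and projects onto $S$. Moreover $\tilde X$ is $\Gamma$-irreducible, and $\gamma$ is optimal for $\tilde\rho$ regarded as a map to $\Gamma$.

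Exactly one simple factor of $\Gamma$ projects non-trivially to $S$. Suppose there is another factor, with adjoint group $G_1$. We then have a surjection $\pi:\Gamma\to G_1\times S$, and $\pi\tilde\rho=(\rho_1,\iota)$, where $\rho_1$ has $G_1$-irreducible image. By Lemma \ref{l:factor}, applied in $\Gamma$ and in $G\times S$, both components of $\pi\circ\gamma$ are optimal. Theorem \ref{t:red} and Lemma \ref{l:opt}(i) give a proper closed subgroup $\Gamma_1$ of $G_1\times S$ containing $\pi(\tilde X)$ and an $R_{\pi\circ\gamma}$-conjugate of $\pi\circ\gamma$. Since $\pi(R_\gamma\cap\Gamma)=R_{\pi\circ\gamma}$, the group $H=\pi^{-1}(\Gamma_1)$ contains an $R_\gamma$-conjugate $\gamma'$ of $\gamma$, which is again optimal. As $\gamma'$ contracts $\tilde\rho(U)$, we have $\tilde X\leqs H^0$. This contradicts the choice of $\Gamma$.

So $\Gamma$ is simple and $\Gamma\to S$ is an isogeny. The root subgroup $R_\gamma\cap\Gamma$ has a coordinate $\zeta$ in which this isogeny takes the form $\zeta\mapsto u(\zeta^{p^i})$, for some $i\geqs 0$. The function $\zeta$ has degree $p^{-i}$ with respect to $\gamma$ and is not constant on $\tilde\rho(U)$, so \eqref{e:intr} forces $i=0$. The isogeny is therefore central, and it is an isomorphism because $S$ is simply connected. Thus $\Gamma$ is the graph of a morphism $\varphi$ extending $\rho$. The cocharacter $(\varphi\circ\lambda_0,\lambda_0)$ is conjugate to $\gamma$ under $R_\gamma\cap\Gamma$, so $\varphi\circ\lambda_0$ is optimal.

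Suppose $\varphi'$ has the same properties, and let $S$ act on $\End(V_0)$ by $g\cdot f=\varphi'(g)f\varphi(g)^{-1}$. The identity map is fixed by $S(q)$. Its $\lambda_0$-weights are non-negative, since two optimal cocharacters define the same filtration of $V_0$. By Lemma \ref{l:closed} it is fixed by $S$, and so $\varphi'=\varphi$.
\end{proof}

We call $\varphi$ the \emph{canonical extension} of $\rho$. The weights of the diagonal torus of $S$ are twice those of $\lambda_0$, so the bounds in Remark 1(b) follow from Proposition \ref{p:height} and Lemma \ref{l:good}.

\section{Proofs of Theorems \ref{t:uni}, \ref{t:reg} and \ref{t:max}}\label{s:app}

\subsection{Conjugacy}

We use the following results of Seitz \cite[Theorems 1.1, 1.2]{Se}. Suppose $G$ is simple, $p$ is good and $x\in G$ has order $p$. Then any two good $A_1$-type subgroups containing $x$ are conjugate, and if $A$ is one of them, then $C_G(x)$ is the product of its unipotent radical and $C_G(A)$.

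\begin{proof}[Proof of Theorem \ref{t:uni}]
Suppose first that $G$ is simple and that the image $X$ of $\rho$ is irreducible. Let $\varphi$ be the canonical extension and put $A=\varphi(S)$. The weights of $\varphi$ on $\g$ are at most $2p-2$. So $\varphi$ involves no Frobenius twist, that is, $S\to A$ is a central isogeny, and $A$ is good. The group $C_G(A)\leqs C_G(X)$ contains no non-trivial torus, so $\rho(u)$ is distinguished. This proves (i). If $\rho'$ also has irreducible image and $\rho'(u)=\rho(u)$, then after conjugation the two canonical extensions have the same image. They then differ by an inner automorphism, so $\rho$ and $\rho'$ are conjugate.

For (ii) in general, we may assume that $\rho(u)=\rho'(u)=x$. Choose Levi subgroups $L_1$ and $L_2$ in which the two images are irreducible. By (i), $x$ is distinguished in both. So $Z(L_1)^0$ and $Z(L_2)^0$ are maximal tori of $C_G(x)$, and we may assume that $L_1=L_2$. Applying the first paragraph to the simple factors of the adjoint group of $L_1$, we may further assume that $\rho$ and $\rho'$ differ by a homomorphism $S(p)\to Z(L_1)$. This homomorphism is trivial, as $S(p)$ is generated by $p$-elements.
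\end{proof}

\subsection{Regular unipotent elements}

\begin{proof}[Proof of Theorem \ref{t:reg}]
Regular unipotent elements have order $p$ only if $p\geqs h$, by \cite[0.4]{Te}. In that case $p$ is good, and each standard Levi subgroup $L$, including $G$, has a principal homomorphism $S\to L$ (see \cite{Serre,Te}). Its restriction to the diagonal torus is the sum $\kappa_L$ of the positive coroots of $L$, and it sends $u$ and its transpose to regular elements of opposite Borel subgroups of $L$. A parabolic subgroup containing a regular unipotent element contains the unique Borel subgroup through that element. So the principal image of $S(p)$ is $L$-irreducible, and by Theorem \ref{t:uni} the homomorphisms with $G$-irreducible image form the class in (i).

If $p=h$, then $h$ is odd and $G=\PGL_p(K)$. Here $\rho$ lifts uniquely to a module of dimension $p$, and $\rho(u)$ is regular exactly when this module is projective. The projective modules of dimension $p$ are the Steinberg module and the projective cover of the trivial module \cite[pp.~48--49]{Al}, which give (i) and (iii). The structure of this projective cover also shows that the simple module $V_i$ of highest weight $i<p$ has $H^1(S(p),V_i)=0$ unless $i=p-3$, in which case the cohomology has dimension $1$.

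Now let $p>h$, and suppose the image of $\rho$ is reducible. Let $P=RL$ be a minimal parabolic subgroup containing it, which we may take to be standard, with unipotent radical $R$. The projection $\bar\rho:S(p)\to L$ has $L$-irreducible image and $\bar\rho(u)$ is regular in $L$. By Theorem \ref{t:uni}, we may assume that $\bar\rho$ is principal. The group $R$ has a central series whose factors are $L$-modules, with the roots of $R$ as their weights \cite{ABS}. Since $L$ contains no regular unipotent element of $G$, the map $\rho$ is not $R$-conjugate to $\bar\rho$, so one of these factors has non-zero first cohomology. Hence some root $\beta$ of $R$ satisfies $\langle\beta,\kappa_L\rangle\geqs p-3$. If $w_L$ is the longest element of the Weyl group of $L$, then
\[
h-2\leqs p-3\leqs\langle\beta,\kappa_L\rangle=\operatorname{ht}(\beta)-\operatorname{ht}(w_L\beta)\leqs h-2.
\]
Therefore $p=h+1$, the root $\beta$ is the highest root, and $\alpha=w_L\beta$ is simple. So $P$ is the maximal parabolic subgroup attached to $\alpha$, and $\alpha$ has coefficient $1$ in $\beta$.

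Conversely, suppose $p$ and $\alpha$ have these properties, and let $\bar\rho$ be principal in $L$. Then $R$ is an $L$-module with highest weight $\beta$ and lowest weight $\alpha$. Its $\kappa_L$-weights are at most $p-3$, with equality only at $\beta$. So $R$ is the direct sum of $V_{p-3}$ and smaller simple modules, and $\dim H^1(S(p),R)=1$. The torus $Z(L)^0$ is transitive on the non-zero classes, which therefore give a single conjugacy class of homomorphisms $\rho(g)=c(g)\bar\rho(g)$. We may take the cocycle $c$ with values in $V_{p-3}$. Restriction to $\langle u\rangle$ is injective on cohomology, so $c(u)\notin(u-1)V_{p-3}$. Thus $c(u)$ has non-zero $\alpha$-coordinate, and $\rho(u)$ is regular. All parabolic subgroups containing the image share a Borel subgroup, and $P$ is minimal among them, so $P$ is the only proper one. Hence distinct roots $\alpha$ give distinct classes.

Finally, suppose the image $X$ lies in a proper parabolic subgroup $P$ and in an $A_1$-type subgroup $A$. Two distinct Sylow $p$-subgroups of $X$ lie in distinct Borel subgroups of $A$. Each of these Borel subgroups contains a regular unipotent element of $G$ belonging to $P$, and so lies in $P$. Then $A\leqs P$. This is impossible, because a connected reductive subgroup containing a regular unipotent element is $G$-irreducible \cite[Theorem 1.2]{TZ}.
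\end{proof}

\subsection{Strong imprimitivity}

\begin{proof}[Proof of Theorem \ref{t:max}]
Let $X=\PSL_2(q)$ be the image of $\rho:S(q)\to G$, and let $\mathcal{A}_X$ be its stabilizer in $\mathcal{A}$. The group $\mathcal{A}$ acts semilinearly on $\g$, compatibly with the adjoint action. If $X$ is not $G$-completely reducible, then it lies in a proper $\mathcal{A}_X$-invariant parabolic subgroup \cite[Proposition 2.2]{LMS}. If $X$ lies in a proper Levi subgroup, then $XC_G(X)$ is a suitable overgroup. So assume that $X$ is $G$-irreducible. Let $\varphi$ be the canonical extension, and put $A=\varphi(S)$ and $\lambda=\varphi\circ\lambda_0$. Comparing weights, we see that $\psi(\tau)=\varphi(u(\tau))$.

\smallskip
\noindent\emph{Case 1. $p$ is good.} Here $p\geqs5$, the $G$-module $\g$ is simple, and $\Lie(A)$ is a simple $X$-submodule of dimension $3$. We show that $A$ stabilizes every such submodule. The common stabilizer of these submodules is then the required overgroup.

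Such a submodule is the image of an $S(q)$-homomorphism $f:M\to\g$, where $M$ is the simple $S$-module of highest weight $2p^i$ and $p^i<q$. Let $f_w$ be the non-zero component of $f\in\operatorname{Hom}(M,\g)$ of lowest $\lambda_0$-weight $w$. Since $s$ fixes $f$, the integer $2w$ is divisible by $q-1$. Since $U$ fixes $f$, taking lowest components shows that $u(\tau)$ fixes $f_w$. So the image of $f_w$ is a non-zero graded $\aq$-submodule of $\g$. It contains a non-zero weight vector fixed by $\psi$, whose weight is at most $w+p^i$. Lemma \ref{l:good} gives $2w\geqs-2p^i>-(q-1)$, and hence $w\geqs0$. By Lemma \ref{l:closed}, $f$ is an $S$-homomorphism.

\smallskip
\noindent\emph{Case 2. $p$ is bad.} By the uniqueness in Theorem \ref{t:can}, the group $C_G(X)$ centralizes $A$. So if $C_G(X)\ne1$, then $C_G(C_G(X))$ is a suitable overgroup.

Next suppose $\g^X\ne0$. By Theorem \ref{t:kempf}(i), this restricted subalgebra has no non-zero nilpotent element, so it is toral. Its centralizer in $G$ is that of a diagonalizable subgroup scheme, hence is smooth, with Lie algebra containing $\g^X$. This centralizer is proper because $\g^G=0$, and so it is a suitable overgroup.

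We may therefore assume that no overgroup of $A$ has non-trivial scheme-theoretic centre. For $p\leqs3$, Thomas \cite[Corollary 2]{Th} shows that an irreducible $A_1$-type subgroup of $E_7$, $E_8$ or $F_4$ lies respectively in $A_1D_6$, in $D_8$, or in one of $B_4$ and $A_1C_3$. (We include $F_4$ to cover the maximal subgroup of $E_8$ in characteristic $3$ that was found later in \cite{CST}.) All of these subgroups have non-trivial scheme-theoretic centre.

This leaves $G=E_8$ and $p=5$. By \cite{LS04} (see also \cite[Theorem 3.1]{Th}), $A$ lies in a subsystem subgroup of maximal rank, or in one of $G_2F_4$, $A_1A_2$ and $B_2$. Subsystem subgroups are excluded by our assumption. So is $G_2F_4$, since the projection of $A$ to $G_2$ lies in $A_2$ or $A_1\tilde A_1$. If $A<A_1A_2$, then its projection to $A_2$ is $\mathrm{SO}_3$. As $N_G(A_1A_2)=(A_1A_2).2$, an element of the outer coset centralizes $A$, which is also excluded.

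So $A<B_2$. As $A$ centralizes no involution, it acts irreducibly on the $5$-dimensional module. The restriction of $\g$ to $B_2$ has the character of the sum of the Weyl modules with highest weights $02$, $06$ and $32$ (see \cite[Theorem 3.1]{Th}), so the highest weight of $A$ on $\g$ is $18$. Proposition \ref{p:height} gives $2q\geqs18$, whence $q\geqs25$. The root subgroups of $A$ act on $\g$ by polynomials of degree at most $18<q$. By interpolation on $\F_q$, every $X$-submodule of $\g$ is $A$-invariant. The common stabilizer of all $X$-submodules is the required overgroup; it is proper because $\g$ is a simple $G$-module and $\Lie(A)$ is one of these submodules.
\end{proof}

\end{document}
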